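# Beating 1 + ln(3/2) for two-dimensional bin packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 2014, the best known asymptotic approximation ratio for packing rectangles into unit squares has been 1 + ln(3/2) ≈ 1.405. We give a deterministic algorithm with asymptotic ratio 1 + ln(16/11) + ε, where 1 + ln(16/11) < 1.375. The same algorithm achieves 1 + ln(4/3) + ε, where 1 + ln(4/3) < 1.288, up to an additive term polylogarithmic in the input numbers. Both results hold with and without rotations.

## 1. Introduction

In two-dimensional geometric bin packing, axis-parallel rectangles (*items*) must be packed without overlap into the minimum number OPT of unit squares (*bins*). Up to an arbitrarily small ε, the best asymptotic ratio has developed as follows.

| Ratio | Source |
|---|---|
| 2 | Kenyon and Rémila [12] |
| 1.691 | Caprara [7] |
| 1.525 | Bansal, Caprara and Sviridenko [4] |
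| 1.5 | Jansen and Prädel [11] |
| 1 + ln(3/2) ≈ 1.405 | Bansal and Khan [6] |

Unless P = NP, there is no asymptotic approximation scheme [5, 8].

Albers, Gálvez and Özdemir [1] studied the *demand* relaxation, in which items may be sliced vertically. They asked for a tight absolute ratio, and whether the asymptotic results for the geometric case can be simplified or improved. A recent paper [2] obtains the absolute ratio 2 and the asymptotic ratio 1 + ln(3/2) + ε for the demand problem, matching the geometric record. We improve the geometric record itself.

**Theorem 1.** For every ε > 0 there are a constant C and a deterministic polynomial-time algorithm for two-dimensional geometric bin packing, with or without 90° rotations, with the following guarantees.

**(a)** On every instance it uses at most (1 + ln(16/11) + ε)·OPT + C bins.

**(b)** If all side lengths are multiples of 1/N, it uses at most (1 + ln(4/3) + ε)·OPT + (2 + log₂N)^C bins.

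The additive term in (b) is o(OPT) whenever log N = OPT^{o(1)}. We do not know how to remove it in general, so (a) is our bound for unrestricted inputs. We make no claim about the demand problem.

**Method.** Suppose the items can be rounded up into large groups of equal size while the optimum grows by a factor ρ. Then sampling from the configuration LP leads to the ratio 1 + ln ρ. This is the Round-and-Approx principle [4, 6], which we use in the iterated form of Kulik, Mnich and Shachnai [14]. Bansal and Khan used ρ = 3/2, from [11]. They also showed that rounding to constantly many sizes must lose a factor 4/3.

Our contribution is a new rounding, a two-dimensional analogue of linear grouping [10]. We arrange similar bins of an optimal solution in a monotone sequence and view it as a motion of rectangles. Each rectangle then takes its horizontal position from one moment and its vertical position from another. The only obstruction is a cycle of rectangles, each pushing the next. Every such cycle pushes in all four directions, so it can be broken in four ways.

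## 2. Preliminaries

**Layouts.** A *layout* on a finite set V is a pair of strict partial orders, ≺ₓ ("left of") and ≺ᵧ ("below"), such that any two distinct elements are comparable in exactly one of them. A packing of rectangles [ℓ_v, r_v] × [b_v, t_v] *respects* the layout if

u ≺ₓ v implies r_u ≤ ℓ_v, and u ≺ᵧ v implies t_u ≤ b_v.

Every packing respects some layout. This is the sequence-pair representation [15].

Conversely, rectangles indexed by V fit in a bin if every x-chain has total width at most 1 and every y-chain has total height at most 1. To see this, place each rectangle as far left and as low as the layout permits.

The relations ≺ₓ ∪ ≺ᵧ and ≺ₓ ∪ ≻ᵧ are linear orders. Indeed, both are tournaments, and a directed triangle would have two consecutive arcs of the same kind, contradicting transitivity.

**Known tools.** A *configuration* is a set of items that fits in one bin. The configuration LP of an item set J minimizes Σ x_F over x ≥ 0, subject to Σ_{F∋i} x_F ≥ 1 for all i ∈ J. We use two published results.

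* **LP** [3]. For fixed ε, with or without rotations, a feasible solution of value at most (1+ε)OPT(J) + O_ε(1) can be computed in polynomial time.
* **Shelf packing** [9]. Items of total area A can be packed into at most 4A + 3 bins in polynomial time. Also, items fit in a rectangle if their sides are at most ε times its corresponding sides and their total area is at most 1 − 2ε times its area.

**Boxes.** A *box* B is a rectangle with items packed inside it. We use four kinds of boxes, and each item i in a box has a *load* a_i.

1. B holds one item, of the same size as B. Here a_i = 1.
2. The items are stacked on top of one another, and a_i = h_i/h(B) ≤ ε.
3. The items stand side by side, and a_i = w_i/w(B) ≤ ε.
4. The items satisfy w_i ≤ εw(B) and h_i ≤ εh(B). Here a_i = area(i)/area(B).

In every box the loads sum to at most 1, and area(i) ≤ a_i·area(B). The next lemma is a form of the structural lemma of [3]. The appendix proves the form we need.

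**Lemma 2.** For every ε ∈ (0, 1/10) there is an integer k with the following property. From any configuration one can discard items of total area at most ε and pack the rest into at most k non-overlapping boxes in a bin. If all item sides are multiples of 1/N, the box coordinates can be chosen to be multiples of 1/N.

We also need the following observation.

**Refilling.** Suppose that several boxes of one kind each fit in a rectangle E. Then any set of their items with total load Y fits in at most Y/(1−3ε) + 1 copies of E.

For kind 1 this is immediate. For the other kinds, split the items greedily into parts of load at most 1 − 2ε. Each part fits in E, and every part except the last has load at least 1 − 3ε.

**Parameters.** Fix ε ∈ (0, 1/10), take k from Lemma 2, and put

δ = ε/k, L = ⌈2^{k+1}/δ⁴⌉, G = ⌈5k/ε⌉, M = GL.

Constants hidden in O(ε) are absolute.

## 3. Rounding along a motion

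A *track* consists of a set V with |V| ≤ k, a layout on V, and a sequence of packings in the unit square that respect this layout. At time j, element v ∈ V occupies the box

B_v(j) = [ℓ_v(j), r_v(j)] × [b_v(j), t_v(j)],

of width w_v(j) and height h_v(j). We require:

* **(T1)** Each of the sequences ℓ_v, r_v, b_v, t_v, w_v, h_v is weakly monotone.
* **(T2)** All widths and heights are at least δ, and each sequence w_v and h_v varies by at most δ/k.

Unless stated otherwise, the times are 0, …, M.

### 3.1 The pushing digraph

Define a digraph on V with four kinds of arcs.

* For u ≺ₓ v, there is a *right arc* u→v if r_u(M) > ℓ_v(0), and a *left arc* v→u if ℓ_v(M) < r_u(0).
* For u ≺ᵧ v, there is an *up arc* u→v if t_u(M) > b_v(0), and a *down arc* v→u if b_v(M) < t_u(0).

A right arc u→v forces both facing sides to move right, because

r_u(M) > ℓ_v(0) ≥ r_u(0) and ℓ_v(M) ≥ r_u(M) > ℓ_v(0).

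The analogous statement holds in each direction. Consequently, no walk has two consecutive arcs of opposite directions.

For sets, A ≺ᵧ B means that u ≺ᵧ v for all u ∈ A and v ∈ B. We define A ≺ₓ B likewise.

**Lemma 3.** If A ≺ₓ B or A ≺ᵧ B, there cannot be both an arc from A to B and an arc from B to A.

*Proof.* By symmetry, let A ≺ᵧ B. Arcs u→v and v′→u′, with u, u′ ∈ A and v, v′ ∈ B, would give

t_u(M) > b_v(0) ≥ t_{u′}(0) > b_{v′}(M) ≥ t_u(M). ∎

**Lemma 4 (four directions).** Every nonempty closed directed walk contains arcs of all four directions.

*Proof.* By symmetry it suffices to exclude cycles without left arcs. Consider the digraph consisting of the up arcs, the down arcs, and an arc u→v for *every* pair u ≺ₓ v. We show that it is acyclic.

Let Z be a shortest cycle. If u ≺ₓ v both lie on Z, then v is the successor of u on Z, since otherwise u→v is a shortcut. Hence no vertex of Z is x-comparable with two others. It cannot have two successors or two predecessors, and u ≺ₓ v ≺ₓ w would give u two successors.

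Take a ≺ᵧ-minimal vertex u of Z. Let A consist of u and its x-comparable partner u′ on Z, if there is one. Every other vertex w of Z is above u. It is also above u′, since w ≺ᵧ u′ would imply u ≺ᵧ u′. Thus A ≺ᵧ Z∖A.

There is no cycle inside A, so Z both leaves and enters A. This contradicts Lemma 3. ∎

### 3.2 Gridlocks

Let

P = {v : w_v(M) > w_v(0), h_v(M) < h_v(0)},

Q = {v : w_v(M) < w_v(0), h_v(M) > h_v(0)}.

For any other box, the width and height are both nondecreasing or both nonincreasing.

A *gridlock* is a nonempty closed directed walk that changes from vertical to horizontal arcs only at vertices of P, and from horizontal to vertical arcs only at vertices of Q. The vertices where it changes are its *turns*.

A gridlock splits into maximal runs of one direction, alternately horizontal and vertical. Horizontal runs lead from P to Q, and vertical runs lead from Q to P. By Lemma 4, runs of all four directions occur.

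The four *walls* are the sets Left and Right of ≺ₓ-minimal and ≺ₓ-maximal elements, and the sets Bottom and Top of ≺ᵧ-minimal and ≺ᵧ-maximal elements.

**Lemma 5.** In every gridlock:

1. Each turn is x-comparable with another turn and y-comparable with another turn.
2. For every wall W and each T ∈ {P, Q}, some turn lies in T∖W.
3. For any two adjacent walls, some turn lies on neither.

*Proof.* (1) Each turn is an end of a horizontal run and of a vertical run. The two ends of a run are comparable by transitivity.

(2) The start of an up run lies in Q∖Top, and the end of a down run lies in P∖Top. The other walls are symmetric.

(3) By (1), the first turn in the linear order ≺ₓ ∪ ≺ᵧ has one turn to its right and one above it. So it lies outside Right ∪ Top. The other pairs are symmetric. ∎

Let R ⊆ V. We say that R *frees* v ∉ R *horizontally* if every maximal x-chain through v meets R. Freeing *vertically* is defined with y-chains.

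The set R *breaks* a gridlock if it contains one of its vertices or frees one of its turns. It is *relieving* if it breaks every gridlock.

### 3.3 The rounding lemma

For 0 ≤ g < G, the *envelope* E_v(g) is the rectangle whose width and height are the maxima of w_v(j) and h_v(j) over gL ≤ j ≤ (g+1)L. The envelopes will be our rounded sizes.

**Lemma 6.** Let R be relieving. There are integers s_v ∈ [0, 2k], for v ∉ R, such that for every g ∈ {0, …, G−2k−1} the envelopes E_v(g+s_v), v ∉ R, fit together in one bin.

*Proof.* Build an auxiliary digraph with nodes vˣ and vʸ for each v ∉ R. Copy the horizontal arcs onto the x-nodes and the vertical arcs onto the y-nodes. For each v that R does not free, add vʸ→vˣ if v ∈ P, and add vˣ→vʸ if v ∈ Q.

A cycle in this digraph would project to an unbroken gridlock, so the digraph is acyclic. Number its nodes in topological order with distinct integers from 1, …, 2k. Let α_v and β_v be the numbers of vˣ and vʸ.

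Fix g. Give v the x-interval it has at time (g+α_v)L and the y-interval it has at time (g+β_v)L. Call this rectangle its *slot*.

*The slots respect the layout.* Let u ≺ₓ v, with x-intervals taken at times j and j′ respectively.

* If there is a right arc u→v, then j < j′ and r_u is nondecreasing. So r_u(j) ≤ r_u(j′) ≤ ℓ_v(j′).
* If there is a left arc v→u, then j > j′ and r_u is nonincreasing. The same inequalities follow.
* If there is neither arc, then max{r_u(0), r_u(M)} ≤ min{ℓ_v(0), ℓ_v(M)}. Monotonicity gives r_u(j) ≤ ℓ_v(j′).

The vertical constraints are checked in the same way.

*Choice of s_v.* First suppose that v is not freed.

* If v ∈ P, then α_v ≥ β_v + 1. Take s_v = β_v.
* If v ∈ Q, then β_v ≥ α_v + 1. Take s_v = α_v.
* Otherwise take s_v = 0 if both dimensions are nondecreasing, and s_v = 2k if not.

In each case, monotonicity shows that E_v(g+s_v) fits in the slot.

If v is freed horizontally, choose s_v ∈ {0, 2k} so that the envelope is no taller than the slot. If v is freed only vertically, choose s_v ∈ {0, 2k} so that the envelope is no wider than the slot.

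*The envelopes fit.* Consider a maximal x-chain of V. If it avoids R, none of its elements is freed horizontally. Its envelopes are then no wider than their slots, so their total width is at most 1.

If the chain meets R, compare with time 0. By (T2), its envelopes have total width at most 1 − δ + k·(δ/k) = 1.

The same argument applies to y-chains, and the chain criterion of Section 2 finishes the proof. ∎

## 4. Small relieving sets

We want a random relieving set that contains each element with small probability. We begin with bounded precision.

**Lemma 7.** Let Λ = (2 + log₂N)^{4k}. Suppose a track has at least (2Λ)^{4^k M+1} packings, and all its coordinates are multiples of 1/N. Then we can select M+1 of its packings, renumber them 0, …, M, and shrink their boxes to obtain a new track such that:

1. For gL ≤ j < (g+1)L, the unshrunk box B_v(j) fits in the new envelope E_v(g).
2. The new track has four pairwise disjoint relieving sets.

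*Proof.* Divide the possible distances between coordinates into *scales*: the set {0} and the intervals [2^i/N, 2^{i+1}/N) for i ≥ 0. At most 2 + log₂N scales occur.

Pick the last packing. Classify the earlier packings by the scales of their distances from it, in each of the at most 4k coordinates. Keep the largest class and repeat. A list of length s ≥ 2 is replaced by one of length at least s/(2Λ), so we can pick 4^k M + 1 packings. Number them from 0 in their original order.

For each coordinate c, the distances of c(0) and c(j) from c(j+1) have the same scale. They therefore differ by a factor of at most 2. Since c is monotone,

|c(j+1) − c(0)| ≥ 2|c(j) − c(0)|.  (1)

For each time j ≥ 1, record, for every box and each dimension, which of its two sides has moved farther since time 0. Break ties arbitrarily. Keep time 0 and M other times with identical records. Inequality (1) persists after renumbering.

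Suppose the left and right sides of a box both move outwards, that is, ℓ_v(M) < ℓ_v(0) and r_v(M) > r_v(0). Freeze the side that moves less at its time-0 position. Do the same for boxes whose bottom and top both move outwards.

This only shrinks boxes. A modified width w′_v is monotone and satisfies w_v(0) ≤ w′_v(j) ≤ w_v(j), and likewise for heights. So the result is a track.

If c is the side that still moves, then (1) gives

w′_v(j+1) = w_v(0) + |c(j+1) − c(0)| ≥ w_v(0) + 2|c(j) − c(0)| ≥ w_v(j).

The same holds for modified heights, which proves property 1.

In the new track, no vertex has outgoing arcs in two opposite directions. Hence the following four sets are disjoint:

* the vertices of P with an outgoing right arc;
* the vertices of P with an outgoing left arc;
* the vertices of Q with an outgoing up arc;
* the vertices of Q with an outgoing down arc.

Every gridlock has a run in each direction, and the start of that run lies in the corresponding set. So all four sets are relieving. ∎

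Without a bound on the precision, we use the walls.

**Lemma 8.** Every track has a random relieving set R with Pr[v ∈ R] ≤ 5/16 for all v.

*Proof.* We use induction on |V|. If |V| ≤ 1, take R = ∅.

Suppose V splits into nonempty sets A and B with A ≺ₓ B or A ≺ᵧ B. By Lemma 3, each gridlock lies in one part. A maximal chain of V that meets a part restricts to a maximal chain of that part. Thus an element freed within its part is also freed in V, and we may take the union of the random sets for A and B.

Now assume there is no such split. Then no element lies on two opposite walls, since it would be comparable with all others in a single order and would give a split.

The first and last elements of ≺ₓ ∪ ≺ᵧ are the *corners* SW and NE. Those of ≺ₓ ∪ ≻ᵧ are the corners NW and SE. Each corner is the unique element on its two walls, and the four corners are distinct. Call an element a *side element* if it lies on exactly one wall, and *interior* if it lies on none.

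Two kinds of relieving sets are immediate.

* Every wall is relieving, because it frees all other elements.
* Every set T∖W, with T ∈ {P, Q} and W a wall, is relieving by Lemma 5(2).

We construct two more kinds from the corners. A corner c is incomparable with its opposite corner in exactly one of the two orders. Let the *cone* K_c be the set of elements comparable with c in that order. Let W_c be the wall of that order that contains c, and let W̄_c be the opposite wall.

By symmetry, it suffices to verify the following properties for c = NW with SE ≺ᵧ NW. In that case K_c = {v : NW ≺ₓ v} and W_c = Left.

**(i) Cones of opposite corners are disjoint.** A common element would imply NW ≺ₓ SE.

**(ii) K_c can meet only two walls: W̄_c and the other wall through c.** Clearly K_c avoids Left. It avoids Bottom because every element of Bottom equals SE or is left of SE.

**(iii) If R ⊇ W_c∖{c}, every gridlock not broken by R has all its turns in K_c.** A maximal x-chain through an element outside K_c ∪ {c} starts in Left∖{c}. So such an element is in R or is freed, and all turns lie in K_c ∪ {c}. No element of K_c is y-comparable with c, so c is not a turn, by Lemma 5(1).

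For T ∈ {P, Q}, define

R_c = (W_c∖{c}) ∪ {interior elements of K_c},

R_{c,T} = (W_c∖{c}) ∪ ((K_c ∩ T)∖W̄_c).

The set R_c is relieving by (ii), (iii) and Lemma 5(3). The set R_{c,T} is relieving by (iii) and Lemma 5(2).

By (i), an interior element lies in at most two cones. By (ii), the second part of R_{c,T} contains only interior elements and side elements of the other wall through c. Recall also that P and Q are disjoint.

These facts give the following upper bounds on inclusion probabilities. All choices within a row are uniform and independent.

**Case 1: the two pairs of opposite corners are comparable in different orders.** The four walls W_c are distinct, and the sets W_c∖{c} partition the elements on walls. Each wall is the other wall of exactly one corner.

| Random set | Corner | Side | Interior |
|---|---|---|---|
| a wall | 1/2 | 1/4 | 0 |
| R_c | 1/4 | 1/4 | 1/2 |
| R_{c,T} | 1/4 | 3/8 | 1/4 |

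Mixing the rows with weights 1/5, 2/5, 2/5 gives 3/10 < 5/16 in every column.

**Case 2: both pairs are comparable in the same order**, say ≺ₓ. Then W_NW = W_NE = Top and W_SW = W_SE = Bottom.

| Random set | Corner | Top or bottom side | Left or right side | Interior |
|---|---|---|---|---|
| Left or Right | 1/2 | 0 | 1/2 | 0 |
| R_c | 1/4 | 1/2 | 0 | 1/2 |
| R_{c,T} | 1/4 | 1/2 | 1/4 | 1/4 |
| T∖Top or T∖Bottom | 1/4 | 1/4 | 1/2 | 1/2 |

Mixing the rows equally gives 5/16 in every column. ∎

## 5. Packing a thinned instance

This section is used only in the analysis. Fix an optimal packing of the instance I into m = OPT bins. If rotations are allowed, orient every item as in this packing.

Apply Lemma 2 to each bin. Also discard every item with area(i) < δa_i, which costs at most kδ = ε further area per bin, and delete empty boxes. The total discarded area is at most 2εm. Every remaining item satisfies

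a_i ≤ area(i)/δ.  (2)

Every remaining box has area at least δ, and hence both sides at least δ.

Label the boxes in each bin and choose a layout that they respect. Classify the bins by their number of boxes, their layout, the kinds of their boxes, and the values ⌊kw_v/δ⌋ and ⌊kh_v/δ⌋. There are O_ε(1) classes.

By the Erdős–Szekeres theorem, any s² numbers contain a monotone subsequence of length s. Applying this at most 6k times shows that any s^{2^{6k}} bins of one class contain s bins that form a track.

Within each class, we repeatedly remove *batches* of M+1 bins. We do this in one of two ways, and write U for the number of bins left over.

* **For Theorem 1(a),** take any M+1 bins that form a track, and apply Lemma 8. Put ρ = 16/11. Then U = O_ε(1).
* **For Theorem 1(b),** find a track long enough for Lemma 7, and remove the M+1 bins which that lemma selects. Use the shrunken track and a uniformly random one of its four relieving sets. Put ρ = 4/3. Then U ≤ (2 + log₂N)^{O_ε(1)}.

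In both cases, each batch has a track and a random relieving set R with

Pr[v ∉ R] ≥ 1/ρ for every v.  (3)

For each batch, label v and index 0 ≤ g < G, form a *group* Γ. It consists of the items in box v of the bins at times gL, …, (g+1)L−1. These L boxes have the same kind, and each fits in E_v(g). The total load a(Γ) is at most L, and there are at most km/L groups.

**Lemma 9.** For every J ⊆ I and p ∈ [0, 1],

OPT(J) ≤ (ρp + O(ε))m + U + 3 + 2 Σ_Γ (a(Γ∩J) − pL)⁺.

*Proof.* The discarded items need at most 8εm + 3 bins. Keep the U leftover bins as they are.

In each batch, also keep the first 2kL bins and the last 2kL + 1 bins. These number at most εM. It remains to pack the groups (v, g′) with 2k ≤ g′ ≤ G−2k−1.

Put λ = pL/(1−3ε) + 1. For each possible relieving set R and each g ∈ {0, …, G−2k−1}, open ⌈ρλ·Pr(R)⌉ bins containing the envelopes given by Lemma 6. There are at most 2^k possible sets R. So the number of bins opened for this batch is at most

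G(ρλ + 2^k) ≤ (ρp + O(ε))M.

Fix a remaining group Γ = (v, g′). For each R that avoids v, the index g = g′ − s_v lies in the permitted range. By (3), the group therefore receives at least λ copies of E_v(g′).

By refilling, Γ∩J needs at most a(Γ∩J)/(1−3ε) + 1 copies. The shortfall is at most 2(a(Γ∩J) − pL)⁺, and we give each missing copy its own bin. Summing over the at most m/M batches proves the lemma. ∎

## 6. The algorithm

Set J₀ = I and τ = ⌈2 ln(1/ε)/δ⌉. For n = 0, …, τ−1, do the following.

1. Compute a near-optimal solution x of the configuration LP of J_n. By splitting configurations and dropping items from them, arrange that Σ_{F∋i} x_F = 1 for every i ∈ J_n. Let F₁, …, F_z be the support, which has polynomial size.
2. Take the least prime π > z/δ², and draw ξ and ζ independently and uniformly from {0, …, π−1}. Select F_j if (ξj + ζ) mod π < ⌈δπx_{F_j}⌉.
3. Open one bin for each selected configuration, keeping one copy of any item covered more than once. Let J_{n+1} be the set of items of J_n that remain uncovered.

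Finally, pack J_τ by shelf packing.

Within a round, the selections are pairwise independent. The probability y_F of selecting F lies between δx_F and δx_F + 1/π. Hence

δ ≤ Σ_{F∋i} y_F ≤ 2δ for all i ∈ J_n, and Σ_F y_F ≤ δ Σ_F x_F + 1.  (4)

Write p_n = (1−δ)^n.

**Lemma 10.** Every item lies in J_τ with probability at most ε. For every group Γ and every n ≤ τ,

𝔼(a(Γ∩J_n) − p_n L)⁺ ≤ 3δL.

*Proof.* Condition on the history before round n. For i ∈ J_n, let ν_i be the number of selected configurations containing i. Then

**1**[ν_i = 0] ≤ 1 − ν_i + ν_i(ν_i−1)/2.  (5)

By (4) and pairwise independence, 𝔼ν_i ≥ δ and 𝔼[ν_i(ν_i−1)/2] ≤ 2δ². So i survives the round with probability at most 1 − δ + 2δ² ≤ 1 − δ/2. Since (1 − δ/2)^τ ≤ ε, the first claim follows.

Let Y_n = a(Γ∩J_n). Multiplying (5) by a_i and summing over Γ∩J_n gives

Y_{n+1} ≤ Y_n − X + Z.

Here X is the sum of a(F∩Γ) over the selected configurations F, and Z ≥ 0 satisfies 𝔼Z ≤ 2δ²L. Also 𝔼X ≥ δY_n.

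By (2), every configuration satisfies a(F∩Γ) ≤ 1/δ. Pairwise independence and (4) give

Var X ≤ Σ_F y_F a(F∩Γ)² ≤ (1/δ) Σ_F y_F a(F∩Γ) ≤ 2L.

Since L ≥ 2/δ⁴, it follows that

𝔼(Y_{n+1} − (1−δ)Y_n)⁺ ≤ √(2L) + 2δ²L ≤ 3δ²L.

Now remove the conditioning and put e_n = 𝔼(Y_n − p_n L)⁺. Then e₀ = 0 and e_{n+1} ≤ (1−δ)e_n + 3δ²L. Hence e_n ≤ 3δL. ∎

**Proof of Theorem 1.** There are at most km/L groups, and kδ = ε. Lemmas 9 and 10, together with OPT(J_n) ≤ m, therefore give

𝔼 OPT(J_n) ≤ (min{1, ρp_n} + O(ε))m + U + 3.

By (4), round n opens at most δ(1+ε)·𝔼 OPT(J_n) + O_ε(1) bins in expectation. The final shelf packing opens at most 4εm + 3 bins in expectation. We have δτ = O(ln(1/ε)) and

δ Σ_{n≥0} min{1, ρp_n} ≤ δ + ∫₀^∞ min{1, ρe^{−s}} ds = δ + 1 + ln ρ.

So the expected total number of bins is at most

(1 + ln ρ + O(ε ln(1/ε)))·m + O_ε(U + 1).

Each round has polynomially many random outcomes, and the number of rounds is constant. We can therefore try every sequence of outcomes and return the best packing. This is a deterministic polynomial-time algorithm satisfying the same bound.

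The algorithm does not depend on how the batches were formed, so both choices of (ρ, U) in Section 5 apply to it. Rescaling ε proves (a) and (b). ∎

## 7. The limit of the rounding

The probability 1/4 obtained in Lemma 7 is best possible. Consider the pinwheel formed by the box [0, ½+a] × [½+a, 1] and its three rotations about the centre of the bin, as a small parameter a > 0 increases. The four boxes form a gridlock, so every relieving set contains one of them. This agrees with the lower bound of 4/3 in [6].

It remains open whether 5/16 can be replaced by 1/4 in Lemma 8. If it can, the proof above gives the ratio 1 + ln(4/3) + ε with a constant additive term on all inputs.

## Appendix: proof of Lemma 2

The proof combines linear grouping [10, 12] with a strip-removal argument like that of Khan and Sharma [13]. It suffices to prove the lemma with O(ε) in place of ε.

**Classification.** We use thresholds σ > μ, both reciprocals of integers, where μ is a sufficiently small function of σ and ε. Iterating this function from 1/2 gives ⌈2/ε⌉ disjoint intervals (μ, σ]. For one of them, the items with a side in that interval have total area at most ε. Discard these items.

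A remaining item is *large* if both sides exceed σ, *wide* if only its width does, *tall* if only its height does, and *small* otherwise. Set the small items aside. Below, "bounded" means bounded in terms of ε and σ, independently of μ.

**Step 1: grouping.** Temporarily allow wide items to be sliced horizontally and tall items to be sliced vertically.

Stack the wide items in order of decreasing width. The stack has height at most 1/σ. Cut it into layers of height ε and discard the first. Round the widths in each other layer up to that layer's maximum, and put the layer in the space formerly occupied by its predecessor. Treat the tall items symmetrically.

We have discarded area at most 2ε, and the occupied area has not increased. The wide pieces now have boundedly many widths, and the tall pieces have boundedly many heights.

**Step 2: discretizing x-coordinates.** Let X initially consist of the multiples of σ in [0, 1], and slice the tall pieces at these points. Process the windows [jσ, (j+1)σ) from left to right. We maintain that X contains both x-coordinates of every wide or large piece that starts in an earlier window.

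For the current window, put η = εσ/|X| and do the following.

* Discard the parts of its tall pieces that lie within distance η to the right of a point of X. Their area is at most εσ.
* Move its remaining tall pieces left by η.
* Move each wide or large piece that starts in the window to the left, until its left side reaches a point of X ∪ ηℤ.

Then add the x-coordinates of these wide and large pieces to X.

Within the window, a horizontal line meets, in order, at most one earlier piece, then tall pieces, and then at most one new wide or large piece. The earlier piece ends at a point of X, and no moving left side passes a point of X. The tall pieces move at least as far as the new piece. Hence no overlap arises.

In total we discard area at most ε, and X remains bounded.

**Step 3: forming boxes.** Slice the tall pieces at all points of X. In each column between consecutive points of X, the wide and large pieces span the full width. The tall pieces occupy at most 1/σ of the gaps that these leave. Call those gaps *tall regions*.

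Draw horizontal lines through the top and bottom of each tall region and each large item. They cut the rest of the bin into boundedly many rectangles, the *wide regions*. Slice the wide pieces along these lines.

Within a wide region, horizontal lines meet only boundedly many different multisets of widths. Permute horizontal layers to make equal multisets adjacent, and sort and left-justify each layer. This gives boundedly many boxes, each exactly filled by a stack of pieces of one width. Treat the tall regions symmetrically, and make each large item a box.

Let K bound both the number of boxes and the number of layers in Step 1. The total area of the boxes is at most that of the original large, wide and tall items. Choose μ ≤ ε²/(2K+1)².

**Step 4: restoring whole items.** Discard the items that were cut between layers in Step 1. Drop the stack boxes whose length in the stacking direction is less than μ/ε. Fill the other stack boxes greedily with unsliced items of the corresponding rounded width or height. Greedy filling loses area at most μ per box, so the total additional loss is O(ε).

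Extending the box edges cuts the uncovered space into at most (2K+1)² cells, whose total area is at least that of the small items. The cells with a side shorter than μ/ε have total area at most ε. Use the other cells as boxes of kind 4. By shelf packing, fill each to an area fraction between 1 − 3ε and 1 − 2ε, until the small items run out. The leftover small items have area at most 4ε.

Since σ comes from a finite list determined by ε, the number of boxes is bounded in terms of ε.

**Step 5: the grid.** Delete empty boxes. If all item sides are multiples of 1/N, round the box sides down to multiples of 1/N. The contents still fit after being pushed left and down. Each side shrinks by a factor of at most 2, which changes ε to at most 2ε in the definitions of the kinds. Finally, push the boxes left and down, so that their coordinates are multiples of 1/N. ∎
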